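\documentclass[a4paper,10pt]{article}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm,geometry,hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\E}{\mathbb{E}}
\renewcommand{\P}{\mathbb{P}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\LL}{\mathcal{L}}
\newcommand{\DD}{\mathcal{D}}
\newcommand{\CC}{\mathsf{C}}
\newcommand{\I}{\mathrm{i}}
\newcommand{\dd}{\mathrm{d}}
\renewcommand{\Im}{\operatorname{Im}}
\renewcommand{\Re}{\operatorname{Re}}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\diag}{diag}
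\DeclareMathOperator{\Cau}{Cau}

\begin{document}
\title{\textbf{Eigenvector distribution and GOE statistics for deformed L\'evy matrices up to the mobility edge}}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study the sum of a random diagonal matrix and a symmetric matrix with independent entries of tail index $\alpha\in(0,2)$. This heavy-tailed Rosenzweig--Porter model contains the L\'evy matrices of Cizeau and Bouchaud. Throughout its delocalized phase, we prove that eigenvectors are completely delocalized, that their entries are asymptotically Gaussian with an explicit random variance, and that the local eigenvalue statistics at fixed energy are those of the GOE. In particular, this phase contains no non-ergodic region. For $\alpha\geqslant1$ it is the whole real line, whatever the potential. For $\alpha\leqslant1$, such results were previously available only near the origin. The proof rests on a uniqueness theorem for the self-consistent equation on the real axis, and on an exactly solvable perturbation by Cauchy matrices.
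\end{abstract}

\noindent\textbf{MSC}: Primary 60B20; secondary 82B44
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

The spectrum of a disordered quantum system is expected to split into two phases, separated by mobility edges. In the first, eigenvectors are localized and eigenvalues are asymptotically independent. In the second, eigenvectors are spread out and eigenvalues behave like those of the Gaussian Orthogonal Ensemble (GOE). Wigner matrices display only the second phase. Their local statistics are universal (see \cite{EY}), and their eigenvector entries are asymptotically Gaussian \cite{BY}.

Whether every delocalized state is of this kind is a more delicate question. In the Rosenzweig--Porter model, a diagonal matrix plus a Wigner matrix whose strength vanishes with the dimension, eigenvectors can occupy a diverging number of sites which is still a vanishing fraction of the volume. Benigni \cite{Ben} proved that their entries are then Gaussian with a Cauchy-shaped variance profile; see \cite{CEH} for recent work on this model. Physicists have long disputed whether such a non-ergodic regime occurs at fixed coupling, next to a mobility edge (see for instance \cite{KAI}). The difficulty is that this region is not perturbative. On random regular graphs, for example, GOE statistics were recently obtained without disorder \cite{OAa,HHW} and for weak disorder \cite{OAb}.

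In this paper we consider the mean-field model for which an intermediate regime was proposed in 1994. L\'evy matrices have independent entries with tail index $\alpha\in(0,2)$. Cizeau and Bouchaud \cite{CB} predicted that they have a mobility edge, and also a mixed phase with non-universal level statistics. Tarquini, Biroli and Tarzia \cite{TBT} argued that the mixed phase is a finite size effect. They conjectured that eigenvectors are ergodic and statistics are GOE in the entire delocalized phase, which should be $\R$ for $\alpha\geqslant 1$ and a bounded interval for $\alpha<1$. Adding a diagonal potential gives the L\'evy--Rosenzweig--Porter model \cite{BT}.

The limiting spectrum of L\'evy matrices was found in \cite{BAG}, and a recursive equation for the resolvent in \cite{BCC}. Bordenave and Guionnet \cite{BGa,BGb} proved partial delocalization for $\alpha>1$, and at small energy for all but countably many $\alpha$. In these two regimes, Aggarwal, Lopatto and Yau \cite{ALY} proved complete delocalization and GOE statistics. Aggarwal, Lopatto and Marcinek \cite{ALM} found the law of the eigenvector entries at small energy. Finally, Aggarwal, Bordenave and Lopatto \cite{ABL} located the mobility edge of the limiting operator for $\alpha$ close to $0$ or $1$. For the matrix itself, their notion of delocalization averages over a positive proportion of the eigenvectors, so it does not distinguish ergodic from non-ergodic states.

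Our results establish the delocalized side of the conjecture of \cite{TBT}. They hold for every $\alpha\in(0,2)$, every symmetric entry law in the domain of attraction, and every distribution of the potential. The only spectral assumption is that the limiting resolvent keeps an imaginary part at the energy considered.

The key ingredient is that the self-consistent equation has at most one non-real solution, even at a real energy. This replaces the quantitative stability estimates which confined earlier proofs to $\alpha>1$ or to small energy. It gives no rate, so we also need a route to universality that uses none.

\subsection{Main Results}

Fix $\alpha\in(0,2)$, put $\beta=\alpha/2$, and let $\nu$ be any probability measure on $\R$.

\begin{definition}\label{def:model}
Let $X$ be a symmetric random variable such that $t\mapsto\P(|X|>t)$ is regularly varying with index $-\alpha$, and let $a_N$ satisfy $N\P(|X|>a_N)\to1$. A \emph{deformed L\'evy matrix} is the $N\times N$ symmetric matrix
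\[
H=\diag(V_1,\dots,V_N)+a_N^{-1}(X_{ij}),
\]
where the $(X_{ij})_{i\leqslant j}$ are copies of $X$, the $V_i$ have law $\nu$, and all these variables are independent.
\end{definition}

L\'evy matrices correspond to $\nu=\delta_0$. A fixed coupling constant can be absorbed in $\nu$ by scaling. We write $\lambda_j$ for the eigenvalues of $H$ and $u_j$ for orthonormal eigenvectors.

Let $\HH$ be the open upper half-plane, and let $(\xi_k)$ be a Poisson process on $(0,\infty)$ with intensity $\Pi(\dd\xi)=\beta\xi^{-1-\beta}\dd\xi$. For $z\in\HH\cup\R$, a \emph{solution at $z$} is a probability measure $P$ on $\HH$ with $\int|g|^\beta\dd P<\infty$ such that
\begin{equation}\label{eq:rde}
g=-\frac1a,\qquad a=z-V+\sum_k\xi_kg_k,
\end{equation}
has law $P$ when $V\sim\nu$, $g_k\sim P$ and $(\xi_k)$ are independent. For $z\in\HH$ there is exactly one solution $P_z$, and it is the limiting law of a diagonal entry of $(H-z)^{-1}$. This is due to \cite{BCC} when $\nu=\delta_0$, and is reproved in Section \ref{sec:local}.

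\begin{definition}
The \emph{delocalized phase} $\A$ is the set of $E\in\R$ such that, under $P_{E+\I\eta}$, $\Im g$ does not tend to $0$ in probability as $\eta\downarrow0$.
\end{definition}

\begin{proposition}\label{prop:phase}
The set $\A$ is open. At each $E\in\A$ there is exactly one solution $P_E$, and $z\mapsto P_z$ is weakly continuous on $\HH\cup\A$, with locally bounded moments of all orders. If $\alpha\geqslant1$, then $\A=\R$. If $\nu=\delta_0$, then $0\in\A$ for every $\alpha$.
\end{proposition}

For $\nu=\delta_0$ and $\alpha<1$, an explicit sufficient condition for $E\in\A$ is given in \cite{ABL}. The results there identify $\A$ with an interval $(-E_{\rm mob},E_{\rm mob})$ when $\alpha$ is close to $0$ or $1$. We will not use them.

For $E\in\A$ and $g\sim P_E$, define the density of states and a random variance by
\begin{equation}\label{eq:sigma}
\rho=\rho(E)=\frac1\pi\E\Im g>0,\qquad
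\sigma^2=\frac{\Im g}{\pi\rho}\overset{d}{=}\frac1{\pi\rho}\,\frac{\Im\Sigma}{(V-E-\Re\Sigma)^2+(\Im\Sigma)^2},
\end{equation}
where $\Sigma=\sum_k\xi_kg_k$. This is the Cauchy profile of \cite{Ben}, with a stable random self-energy in place of a deterministic one. Let $\mathrm{Sine}_1$ be the bulk scaling limit of the GOE with unit intensity. It is a simple, translation invariant point process, and it is also the scaling limit of the circular orthogonal ensemble \cite{Meh}.

\begin{theorem}[Gaussian eigenvectors and GOE statistics]\label{theo:main}
Let $E\in\A$, with $\nu\neq\delta_E$, and let $m\geqslant1$. Let $(x_j)$ be a $\mathrm{Sine}_1$ process, $\sigma_1,\dots,\sigma_m$ copies of $\sigma$, and $\mathcal N_{j,a}$ standard Gaussian variables, all independent. Let $f:\R\times\R^m\to\R$ be bounded and continuous, with $f(x,v)=f(x,-v)$ and $f(x,v)=0$ for large $|x|$. Then, in distribution,
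\[
\sum_jf\Big(N\rho(\lambda_j-E),\big(\sqrt Nu_j(a)\big)_{a\leqslant m}\Big)\xrightarrow[N\to\infty]{}\sum_jf\Big(x_j,(\sigma_a\mathcal N_{j,a})_{a\leqslant m}\Big).
\]
In particular, $\sum_j\delta_{N\rho(\lambda_j-E)}$ converges in distribution to $\mathrm{Sine}_1$.
\end{theorem}

The condition $\nu\neq\delta_E$ removes one energy when the potential is constant, and none otherwise. The theorem determines the empirical distribution of each individual eigenvector.

\begin{corollary}[Quantum unique ergodicity]\label{cor:que}
Let $E$ be as in Theorem \ref{theo:main} and $T>0$. Let $I\subset\{1,\dots,N\}$ be deterministic with $|I|\to\infty$, and let $f$ be even and continuous with polynomial growth. Then, in probability,
\[
\max_{j:\,|\lambda_j-E|\leqslant T/N}\Big|\frac1{|I|}\sum_{i\in I}f\big(\sqrt Nu_j(i)\big)-\E f(\sigma\mathcal N)\Big|\to0,
\]
where $\mathcal N$ is a standard Gaussian variable independent of $\sigma$.
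\end{corollary}

Taking $f(x)=x^2$ shows that the mass of $u_j$ on $I$ is $(1+o(1))|I|/N$. Taking $f(x)=|x|^{2q}$ shows that $N^{q-1}\sum_i|u_j(i)|^{2q}$ tends to a finite positive constant for every $q>0$. Thus all these fractal dimensions equal one, however close $E$ is to the mobility edge. The last result treats all eigenvectors simultaneously.

\begin{theorem}[Complete delocalization]\label{theo:deloc}
For every compact $K\subset\A$ and every $\varepsilon>0$,
\[
\P\big(\|u_j\|_\infty\leqslant N^{-1/2+\varepsilon}\text{ for all $j$ such that }\lambda_j\in K\big)\to1.
\]
\end{theorem}

\begin{remark}
Our statements carry no rate of convergence. In the regimes covered by \cite{ALY}, that paper gives stronger probability bounds. We do not prove the Poisson statistics conjectured outside $\A$.
\end{remark}

\subsection{Method of Proof}

We keep the three-step outline of \cite{EY,Ben}, but we do not use Dyson Brownian motion.

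\paragraph{First step: local law.} We couple two solutions of \eqref{eq:rde}, as in \cite{AB}, and compare them with the hyperbolic quantity used by Froese, Hasler and Spitzer \cite{FHS}. This quantity is subharmonic for a Markov chain with an explicit invariant measure, of the kind appearing in work of Anantharaman and Sabri \cite{AS}. This forces equality in a Cauchy--Schwarz inequality, and uniqueness follows. A continuity argument then gives a local law whenever $N\Im z\to\infty$. Having no rate, we cannot take a union bound over $z$. Instead we select a bad point $z$ at random, by a rule that is insensitive to any single row. This device comes from differential privacy \cite{MT,BNS}.

\paragraph{Second step: relaxation.} We add to $H$ a matrix $\varepsilon\Gamma\CC\Gamma^\top$, where $\Gamma$ has Gaussian columns and $\CC$ belongs to the Cauchy ensemble \cite{Hua,Bro}. As in Lloyd's model \cite{Llo}, integrating out $\CC$ amounts to adding an imaginary potential. Corners of the resolvent at a \emph{real} energy are then exactly Cauchy distributed, with a parameter given by the local law. The role of Cauchy laws for such corners is known from scattering theory \cite{Bro,AW}.

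\paragraph{Third step: invariance of local statistics.} A positive fraction of the rows of $H$ consist of one large entry and many small ones. Each of these acts on the rest of the matrix as a Gaussian rank-one perturbation, and all strengths occur. Planting finitely many more is undetectable, so the perturbation of the second step does not change the limit. Measure-preserving local changes were used in a similar spirit in \cite{OAb} to produce GOE noise.

\medskip
The three steps occupy Sections \ref{sec:local}, \ref{sec:relax} and \ref{sec:approx}. In Section \ref{sec:proofs} we recover eigenvalues and eigenvectors from large corners of the resolvent, an idea related to the ergodic decomposition of Borodin and Olshanski \cite{BO}.

\section{Local laws}\label{sec:local}

We write $\eta=\Im z$, and $c,C$ for positive constants that may change from line to line. The bracket $\langle x,y\rangle=\sum x_iy_i$ is bilinear. A sequence of random variables is $O_\P(1)$ if it is tight.

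\subsection{Uniqueness for the self-consistent equation}

If $y_k\geqslant0$ are i.i.d.\ and independent of $(\xi_k)$, then
\begin{equation}\label{eq:stable}
\sum_k\xi_ky_k\overset d=(\E y_1^\beta)^{1/\beta}S,
\end{equation}
where $S=\sum\xi_k$ is positive $\beta$-stable. The variable $S$ has finite negative moments and a bounded continuous density, positive on $(0,\infty)$, and $\P(S>t)\leqslant Ct^{-\beta}$. Put $y(P)=\int(\Im g)^\beta\dd P$. By \eqref{eq:stable}, every solution satisfies
\begin{equation}\label{eq:mom}
\E|g|^p\leqslant\E(\Im a)^{-p}\leqslant C_p\,y(P)^{-p/\beta}\qquad(p>0).
\end{equation}
We also note that the law of $\sum\xi_kg_k$ is continuous along weakly convergent sequences of laws of $g_k$ with bounded first moments, also for vector-valued $g_k$. Indeed, the terms with $\xi_k\leqslant\delta$ contribute $O(\delta^{1-\beta})$ in $L^1$.

\begin{proposition}\label{prop:unique}
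For every $z\in\HH\cup\R$ there is at most one solution at $z$.
\end{proposition}

\begin{proof}
Let $P,P'$ be solutions. Given a coupling of them, take i.i.d.\ pairs $(g_k,g_k')$ with this law and form $a,a'$ as in \eqref{eq:rde}, with the same $V$ and $(\xi_k)$. The law of $(g,g')=(-1/a,-1/a')$ is again a coupling. This defines a continuous self-map of a compact convex set, which has a fixed point by the Schauder--Tychonoff theorem. We use this fixed point. Put
\[
\Delta=\frac{|g-g'|^2}{\Im g\,\Im g'}=\frac{|a-a'|^2}{\Im a\,\Im a'},\qquad
\Delta_k=\frac{|g_k-g_k'|^2}{\Im g_k\,\Im g_k'},\qquad b_k=\xi_k\Im g_k.
\]
The Cauchy--Schwarz inequality gives
\begin{equation}\label{eq:cs}
|a-a'|^2\leqslant\Big(\sum_k\xi_k\Im g_k'\Big)\Big(\sum_kb_k\Delta_k\Big),\qquad\text{hence}\qquad\Delta\leqslant\frac{\sum_kb_k\Delta_k}{\Im a}.
\end{equation}

\emph{Step 1: $\Delta$ has finite moments.} Let $F(t)=\P(\Delta>t^2)$. The terms with $\Delta_k\leqslant t^2$ contribute at most $t\sqrt{\Im a\Im a'}$ to $|a-a'|$. So if $\Delta>4t^2$ and $\Im a\Im a'\geqslant t^{-1/2}$, then $\sum_{k:\Delta_k>t^2}\xi_k|g_k-g_k'|>t^{3/4}$. By \eqref{eq:stable} and \eqref{eq:mom}, for every $p$,
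\[
F(2t)\leqslant Ct^{-3\beta/4}\,\E\big[|g-g'|^\beta;\Delta>t^2\big]+O(t^{-p})\leqslant Ct^{-\beta/2}F(t)+O(t^{-p}).
\]
In the second inequality we separated the event $|g-g'|>t^{1/4}$. By iteration, $F$ decays faster than any power.

\emph{Step 2: an invariant weight.} For $\xi>0$ and $g,\hat g\in\HH$, with $\hat g=-1/\hat a$, define
\[
\mathcal T(\xi,g,\hat g)=\frac{\xi\Im g\,\Im\hat g}{|1-\xi g\hat g|^2}=\frac{\xi\Im g\,\Im\hat a}{|\hat a+\xi g|^2},\qquad
w(g)=\iint\mathcal T(\xi,g,\hat g)\,\Pi(\dd\xi)P(\dd\hat g).
\]
The first expression is symmetric in $g,\hat g$, and the second is at most $1/4$. Hence $\mathcal T\leqslant\min(1,4\xi|g\hat g|)$ and $0<w(g)\leqslant C|g|^\beta$. By Step 1 and \eqref{eq:mom}, $\E[w(g)\Delta]<\infty$. We compute
\[
J=\E\sum_{k\neq l}\frac{b_lb_k\Delta_k}{|a|^2}
\]
in two ways, using the Mecke formula for the marked Poisson process $(\xi_k,g_k,g_k')$.

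First single out the point $l$ and put $\hat a=a-\xi_lg_l$. Then $b_l/|a|^2=\mathcal T(\xi_l,g_l,-1/\hat a)/\Im\hat a$, and the symmetry of $\mathcal T$ gives
\[
J=\E\Big[w(g)\frac{\sum_kb_k\Delta_k}{\Im a}\Big].
\]
Next single out $k$ and put $\hat a=a-\xi_kg_k$. Since $\sum_{l\neq k}b_l\leqslant\Im\hat a$, we get
\[
J\leqslant\E\sum_k\mathcal T(\xi_k,g_k,-1/\hat a)\Delta_k=\E[w(g)\Delta].
\]
Therefore both inequalities in \eqref{eq:cs} are almost surely equalities.

\emph{Step 3: the case of equality.} The ratio $(g_k-g_k')/\Im g_k'$ does not depend on $k$. These ratios are i.i.d., so they equal a deterministic $\zeta\in\mathbb C$. Thus $a-a'=\zeta(\Im a'-\eta)$. Since $(g,g')$ has the law of $(g_k,g_k')$, also
\[
\frac{a-a'}{aa'}=g-g'=\zeta\Im g'=\zeta\,\frac{\Im a'}{|a'|^2}.
\]
If $\zeta\neq0$, then $a$ is a positive multiple of $\overline{a'}$, which is impossible because $a,a'\in\HH$. So $g=g'$.
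\end{proof}

For $z\in\HH$, a solution exists by the same fixed point theorem, applied to laws on $\{\Im g\geqslant0,\ |g|\leqslant1/\eta\}$.

\begin{proof}[Proof of Proposition \ref{prop:phase}]
Let $P_n$ be solutions at $z_n\to z$, with $\Im z_n+y(P_n)\geqslant c$. Their moments are bounded, by \eqref{eq:mom} or by $|g|\leqslant1/\eta$. For any limit point we have $\Im a>0$ almost surely, so this limit point is a solution at $z$. By uniqueness, $P_n$ converges to it. In particular, $y(z):=y(P_z)$ is continuous on $\HH$.

If $E\in\A$, then $\limsup_{\eta\downarrow0}y(E+\I\eta)>0$. So $P_E$ exists, and every limit point of $y(z)$ as $z\to E$ in $\HH$ is either $0$ or $y(P_E)$. If both occurred, the intermediate value theorem would produce the limit point $y(P_E)/2$. Hence $y$ is bounded below on a half-disc centered at $E$. This gives the openness of $\A$, the continuity and the moment bounds. The same argument shows that $y(E+\I\eta)\to0$ when $E\notin\A$.

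If $\nu=\delta_0$ and $z=\I\eta$, the fixed point can be found among laws on the imaginary axis. Then $y=\E(\eta+y^{1/\beta}S)^{-\beta}$, which prevents $y\to0$. So $0\in\A$.

Now suppose that $\alpha\geqslant1$ and $E\notin\A$. Let $z=E+\I\eta$ with $\eta\downarrow0$, and put $x_\pm=\E(\Re g)_\pm^\beta$. Then $\Re a$ has the law of $E-V+x_+^{1/\beta}S-x_-^{1/\beta}S'$, with $S'$ an independent copy of $S$. As $S$ has a bounded density,
\[
\max(x_+,x_-)\leqslant\E|\Re a|^{-\beta}\leqslant C/\max(x_+,x_-).
\]
So along a subsequence $x_\pm\to\bar x_\pm<\infty$, and $a$ converges in law to a real variable $a_0$. Fatou's lemma gives $\bar x_\mp\geqslant\E[|a_0|^{-\beta};\pm a_0>0]$. If $\bar x_+=\bar x_-=0$, then $a_0=0$ and $|g|\to\infty$, contradicting $\E|g|^\beta\leqslant x_++x_-+y$. If $\bar x_\pm>0$, then $\P(\pm a_0>0)>0$, so $\bar x_\mp>0$. Thus both limits are positive.

Split $(\xi_k)$ into two independent processes of intensity $\Pi/2$, and write $a=z-V+\Sigma'+\Sigma''$ accordingly. The event $B=\{\Im\Sigma'\geqslant y^{1/\beta}\}$ has a positive probability that does not depend on $\eta$, and
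\[
y=\E\big[(\Im a)^\beta|a|^{-\alpha}\big]\geqslant y\,\E\big[\mathbf 1_B|a|^{-\alpha}\big].
\]
Along a further subsequence, $(\mathbf 1_B,z-V+\Sigma')$ converges in law to a real pair. The independent variable $\Sigma''$ converges to a real variable with a continuous positive density. Since $|t|^{-\alpha}$ is not integrable at $0$, Fatou's lemma gives $\E[\mathbf 1_B|a|^{-\alpha}]\to\infty$, a contradiction.
\end{proof}

\subsection{A lower bound on quadratic forms}

Let $h_0=X/a_N$. By regular variation and Karamata's theorem \cite{BGT}, for each $t>0$,
\begin{equation}\label{eq:rv}
N\P(|h_0|>t)\to t^{-\alpha},\qquad N\E[h_0^2;|h_0|\leqslant t]\to\frac{\alpha}{2-\alpha}t^{2-\alpha}.
\end{equation}
Moreover $a_N\geqslant N^{1/2}$ for large $N$, and $1-\E\cos(uh_0)\geqslant c\,\P(1\leqslant u|h_0|\leqslant2)$. So Potter's bounds give, for large $N$,
\begin{equation}\label{eq:char}
0\leqslant\E\cos(uh_0)\leqslant1-cu^\beta/N\qquad\text{for }1\leqslant u\leqslant N^{1/3}.
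\end{equation}
The Gaussian integral in the next proof is borrowed from \cite{BGa}.

\begin{lemma}\label{lem:smallball}
For $c_0\in(0,1)$ and $p\in\mathbb N$ there are $L_p,C_p$ with the following property. Let $L_p\leqslant L\leqslant N$. Let $B$ be a real symmetric matrix of size $N-1$ with $0\leqslant B\leqslant N/L$, such that $\mathcal J=\{i:c_0\leqslant B_{ii}\leqslant1/c_0\}$ has at least $N/5$ elements. If the entries of $h$ are independent copies of $h_0$, then $\E(N^{-1}+\langle h,Bh\rangle)^{-p}\leqslant C_p$.
\end{lemma}

\begin{proof}
Let $Z$ be a centered Gaussian vector with covariance $B$, and let $1\leqslant t\leqslant N^{1/6}$. Then
\[
\E e^{-t^2\langle h,Bh\rangle/2}=\E_Z\prod_i\E_{h_0}\cos(tZ_ih_0).
\]
If $t^{-1/2}\leqslant|Z_i|\leqslant t$ for a quarter of the $i\in\mathcal J$, the product has modulus at most $\exp(-ct^{\beta/2})$ by \eqref{eq:char}. By Markov's inequality, the probability that $|Z_i|>t$ for a quarter of the $i\in\mathcal J$ is at most $Ce^{-ct^2}$. The remaining event, $\mathcal E$, is that $|Z_i|<t^{-1/2}$ for half of the $i\in\mathcal J$.

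Put $k=12p$. Call $(i_1,\dots,i_k)\in\mathcal J^k$ good if $|B_{i_ai_b}|\leqslant c_0/(2k)$ for all $a\neq b$. For $i\in\mathcal J$ we have $\sum_jB_{ij}^2\leqslant N/(c_0L)$. So the proportion of tuples that are not good is at most $C/L\leqslant2^{-k-1}$. For a good tuple, $(Z_{i_a})_a$ has covariance at least $c_0/2$, so all its entries are smaller than $t^{-1/2}$ with probability at most $Ct^{-k/2}$. On $\mathcal E$, a proportion at least $2^{-k-1}$ of all tuples are good and have this property. Hence $\P(\mathcal E)\leqslant Ct^{-k/2}$.

We obtain $\P(\langle h,Bh\rangle\leqslant t^{-2})\leqslant Ct^{-6p}$ for $t\leqslant N^{1/6}$. The event $\langle h,Bh\rangle\leqslant N^{-1/3}$ then contributes at most $N^p\cdot CN^{-p}$ to the moment, and its complement contributes $O(1)$.
\end{proof}

\subsection{Local law for deformed L\'evy matrices}

Let $G(z)=(H-z)^{-1}$ and $\LL(z)=N^{-1}\sum_i\delta_{G_{ii}(z)}$. A superscript $(1)$ refers to the matrix with the first row and column removed. If $h$ is the off-diagonal part of the first row, the Schur and Ward identities read
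\begin{equation}\label{eq:schur}
G_{11}=-\frac1{z-H_{11}+\langle h,G^{(1)}h\rangle},\qquad\sum_j|G_{ij}|^2=\frac{\Im G_{ii}}\eta.
\end{equation}
They imply $\sum_{i\neq1}|G_{ii}-G^{(1)}_{ii}|=\sum_{i\neq1}|G_{i1}|^2/|G_{11}|\leqslant1/\eta$.

Let $\mathbf d$ be the Wasserstein-$1$ distance between measures transported to the closed unit disc by $g\mapsto(g-\I)/(g+\I)$. For $\eta\leqslant1$ we get
\begin{equation}\label{eq:rank}
\mathbf d\big(\LL(z),\LL^{(1)}(z)\big)\leqslant C/(N\eta).
\end{equation}
By the Schwarz--Pick lemma, $z\mapsto\LL(z)$ is $\frac12$-Lipschitz from the hyperbolic metric to $\mathbf d$.

Fix a compact $K\subset\A$, and put
\[
\DD=\{z:\Re z\in K,\ 0<\eta\leqslant1\},\qquad D(z)=\mathbf d(\LL(z),P_z).
\]
By Proposition \ref{prop:phase}, the laws $P_z$, $z\in\overline\DD$, form a compact family on $\HH$. So there is $c_0>0$ such that every measure within distance $2c_0$ of one of them gives mass at least $1/4$ to $\{c_0\leqslant\Im g\leqslant1/c_0\}$. Apply Lemma \ref{lem:smallball} to $B=\Im G^{(1)}(z)$. For $z\in\DD$ with $N\eta\geqslant L_p$, it gives
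\begin{equation}\label{eq:cond}
\E\big[|G_{11}(z)|^p\,\big|\,H^{(1)}\big]\leqslant C_p\quad\text{on the event }\{D^{(1)}(z)\leqslant2c_0\}.
\end{equation}
By \eqref{eq:rank} and exchangeability, after enlarging $L_p$,
\begin{equation}\label{eq:uncond}
\E\big[|G_{ii}(z)|^p;\,D(z)\leqslant c_0\big]\leqslant C_p\quad\text{for all }i.
\end{equation}

\begin{theorem}[Local law]\label{theo:local}
We have $\sup_{z\in\DD_N}D(z)\to0$ in probability for each of the following domains:
\begin{itemize}
\item[(a)] $\DD_N=\{z\in\DD:N\eta\geqslant(\log N)^3\}$;
\item[(b)] $\DD_N=\{E_N+\I\eta:\eta_N\leqslant\eta\leqslant1\}$, where $E_N\in K$ and $N\eta_N\to\infty$.
\end{itemize}
\end{theorem}

We first derive the self-consistent equation at a spectral parameter that may be random.

\begin{lemma}\label{lem:cavity}
Let $\Q=\Q_N$ be laws of a pair $(H,z)$, with $z\in\DD$, that are invariant under permutations of the indices. Suppose that $\Q$ is within $o(1)$, in total variation, of a law $\Q^\circ$ under which the first row is distributed as in Definition \ref{def:model} and is independent of $(H^{(1)},z)$. Suppose that, under $\Q$, we have $N\eta\to\infty$ and $\int|g|\,\dd\LL(z)=O_\P(1)$. If $\eta\geqslant c$, or if $\Q(D(z)\leqslant c_0)\to1$, then $D(z)\to0$ in $\Q$-probability.
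\end{lemma}

\begin{proof}
Let $(z,P,g)$ be a subsequential limit in law of $(z,\LL(z),G_{11}(z))$. Almost surely, $P$ has a finite first moment, and $\Im z>0$ or $P(\HH)>0$. By exchangeability, the conditional law of $g$ given $(z,P)$ is $P$.

We compute this conditional law a second time, under $\Q^\circ$. By \eqref{eq:rank}, $P$ is also the limit of $\LL^{(1)}(z)$, whose first moment is tight. Condition on $(H^{(1)},z)$. Outside an event of probability $O(t^{-\alpha})$, all the $|h_i|$ are at most $t$. After this truncation, symmetry, \eqref{eq:rv} and the Ward identity give
\[
\E\Big|\sum_{i\neq j}h_ih_jG_{ij}^{(1)}\Big|^2\leqslant\frac{C_t}{N\eta}\int\Im g\,\dd\LL^{(1)}(z)\to0.
\]
The points $(h_i^2,G^{(1)}_{ii})$ with $h_i^2>\delta$ converge to a Poisson process of intensity $\Pi\otimes P$ on $\{\xi>\delta\}$. The remaining diagonal terms contribute $O_\P(\delta^{1-\beta})$. By \eqref{eq:schur}, $-1/G_{11}$ therefore converges to the variable $a$ of \eqref{eq:rde} built from $P$, and $\Im a>0$ almost surely. So $P$ is a solution at $z$, and $P=P_z$ by Proposition \ref{prop:unique}. We conclude by the continuity of $z\mapsto P_z$ on $\overline\DD$.
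\end{proof}

\begin{proof}[Proof of Theorem \ref{theo:local}]
Since $\A$ is open, we may assume that $K$ is an interval, so that $\DD_N$ is connected. Lemma \ref{lem:cavity} gives $D(z)\to0$ for deterministic $z$ with $\eta\geqslant c$. In particular, $P_z$ inherits the Lipschitz property of $\LL(z)$, and $D$ is $1$-Lipschitz for the hyperbolic metric.

Fix $\varepsilon\leqslant c_0/4$. Let $\mathcal Z$ be a maximal $\varepsilon/2$-separated subset of $\DD_N$ for this metric. In case (a) it has polynomial size, and in case (b) its heights grow geometrically. In both cases
\begin{equation}\label{eq:net}
\sum_{z\in\mathcal Z}e^{-\varepsilon\sqrt{N\Im z}}\to0.
\end{equation}
With high probability, $D<2\varepsilon$ at a given point of height one. If also $\sup_{\DD_N}D\geqslant3\varepsilon$, then $D$ takes the value $5\varepsilon/2$, and so $D(z)\in[2\varepsilon,3\varepsilon]$ for some $z\in\mathcal Z$. Suppose that this last event has probability at least $c$ along a subsequence. Define
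\[
W(z)=\exp\Big(\sqrt{N\Im z}\,\min\{D(z)-2\varepsilon,\ 3\varepsilon-D(z)\}\Big),\qquad
\Q(\dd H,z)\propto\frac{W(z)}{1+\sum_{z'\in\mathcal Z}W(z')}\,\P(\dd H),
\]
for $z\in\mathcal Z$. On that event some weight is at least one, so the normalizing constant is at least $c/2$. By \eqref{eq:net},
\begin{equation}\label{eq:middle}
\Q\big(\varepsilon\leqslant D(z)\leqslant4\varepsilon\big)\to1.
\end{equation}
Define $\Q^\circ$ in the same way, with $D^{(1)}$ in place of $D$. By \eqref{eq:rank}, each weight changes by a factor $\exp(O((N\Im z)^{-1/2}))$, so $\dd\Q/\dd\Q^\circ\to1$ uniformly. Under $\Q^\circ$, the first row has its original law and is independent of $(H^{(1)},z)$. Exchangeability and \eqref{eq:cond} give
\[
\E_\Q\Big[\int|g|\,\dd\LL(z);\,D(z)\leqslant c_0\Big]\leqslant2\,\E_{\Q^\circ}\big[|G_{11}(z)|;\,D^{(1)}(z)\leqslant2c_0\big]\leqslant C.
\]
Lemma \ref{lem:cavity} now applies, and contradicts \eqref{eq:middle}.
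\end{proof}

\subsection{Estimates on the real axis}

From now on $E\in\A$ is fixed. To avoid eigenvalues, we move it by a microscopic random amount, which we keep track of. Let $\omega$ be uniform on $[0,1]$ and independent of $H$, and put
\[
E'=E+\frac\omega N,\qquad\mu_j=N(\lambda_j-E'),\qquad v_j=\sqrt Nu_j,\qquad R=(H-E')^{-1}=\sum_j\frac{v_jv_j^\top}{\mu_j}.
\]
Theorem \ref{theo:local}(b) applies, conditionally on $\omega$, however slowly $N\eta_N$ diverges. Together with \eqref{eq:uncond}, it shows that, as $N\to\infty$ and then $L\to\infty$,
\begin{equation}\label{eq:iter}
\LL(E'+\I L/N)\to P_E\quad\text{in probability, with all moments.}
\end{equation}

\begin{lemma}\label{lem:tight}
Let $r(i)=N^{-1}\sum_kR_{ik}^2=\sum_jv_j(i)^2/\mu_j^2$. For fixed $T$ and $p$, the variables
\[
\#\{j:|\mu_j|\leqslant T\},\qquad\frac1{\min_j|\mu_j|},\qquad\frac1N\sum_i\big(r(i)^p+|R_{ii}|^p\big)
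\]
are tight. Moreover, $\sum_{|\mu_j|>T}\mu_j^{-2}\to0$ in probability as $N\to\infty$ and then $T\to\infty$.
\end{lemma}

\begin{proof}
At $z=E'+\I L/N$ we have $\Im G_{ii}=\sum_jLv_j(i)^2/(\mu_j^2+L^2)$. Averaging over $i$ and using \eqref{eq:iter} gives the claim on the number of eigenvalues and, with $L=T$, the last claim. Let $\kappa=\min_j|\mu_j|$. For $\delta\leqslant1$,
\[
\P(\kappa<\delta\,|\,H)\leqslant2\delta\,\#\{j:|\lambda_j-E|\leqslant2/N\},
\]
so $1/\kappa$ is tight. Finally, comparing the spectral sums term by term,
\[
r(i)\leqslant(L^{-1}+L\kappa^{-2})\Im G_{ii},\qquad|R_{ii}-G_{ii}|\leqslant(1+L/\kappa)\Im G_{ii},
\]
and \eqref{eq:iter} concludes.
\end{proof}

A minor of $H$ of size $n=N-o(N)$ is again a deformed L\'evy matrix, since $n\P(|X|>a_N)\to1$. The results of this section and the next therefore apply to it, with the same $E'$.

\section{Relaxation by a Cauchy perturbation}\label{sec:relax}

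A \emph{standard Cauchy matrix} $\CC=\CC_M$ is a real symmetric $M\times M$ matrix with density proportional to $|\det(\CC-\I)|^{-M-1}$. Its law is invariant under orthogonal conjugation and under $\CC\mapsto-\CC$. For a complex symmetric $Z$ with $\Im Z\geqslant0$, let $\Cau(Z)$ be the law of
\[
\Re Z+(\Im Z)^{1/2}\,\CC\,(\Im Z)^{1/2}.
\]
It depends continuously on $Z$. The following properties are classical \cite{Hua,Bro}.

\begin{lemma}\label{lem:cauchy}
Let $Y\sim\Cau(Z)$ with $\Im Z>0$. Then $-Y^{-1}\sim\Cau(-Z^{-1})$. If $m\leqslant M$, $B$ is a real $M\times m$ matrix and $A$ is real symmetric, then $A+B^\top YB\sim\Cau(A+B^\top ZB)$.
\end{lemma}

\begin{proof}
The density of $Y$ is proportional to $|\det(Y-Z)|^{-M-1}$, and inversion has Jacobian $|\det Y|^{-M-1}$. This gives the first claim. For the second, by polar decomposition and orthogonal invariance, it suffices to show that the corner $\CC'$ of size $M-1$ is standard Cauchy. With $(b,x)$ the last column of $\CC$,
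\[
\det(\CC-\I)=\det(\CC'-\I)\big(x-\I-\langle b,(\CC'-\I)^{-1}b\rangle\big).
\]
Integrating over $x$ produces a multiple of $(1+\langle b,(1+\CC'^2)^{-1}b\rangle)^{-M}$. Integrating this over $b$ produces a multiple of $|\det(\CC'-\I)|$, as required.
\end{proof}

Write $[B]_m$ for the upper left $m\times m$ corner of $B$. Let $\mathbf R_m$ have conditional law $\Cau(\diag(g_1,\dots,g_m))$, where the $g_a$ are i.i.d.\ with law $P_E$. We take it independent of $\omega$.

\begin{proposition}\label{prop:relax}
Let $M=M_N\to\infty$. Let $\Gamma$ be an $N\times M$ matrix with independent centered Gaussian entries of variance $1/N$, with $\Gamma,\CC_M,H,\omega$ independent. As $N\to\infty$ and then $L\to\infty$,
\[
\Big(\omega,\Big[\big(H+\tfrac LM\Gamma\CC_M\Gamma^\top-E'\big)^{-1}\Big]_m\Big)\to(\omega,\mathbf R_m)\quad\text{in distribution.}
\]
\end{proposition}

\begin{proof}
Put $\varepsilon=L/M$ and $\eta=L/N$. Woodbury's formula states that
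\begin{equation}\label{eq:wood}
(H+\Gamma Y\Gamma^\top-E')^{-1}=R-R\Gamma(Y^{-1}+\Gamma^\top R\Gamma)^{-1}\Gamma^\top R.
\end{equation}
For $Y=\varepsilon\CC_M$ we have $Y^{-1}\sim\Cau(\I/\varepsilon)$. By Lemma \ref{lem:cauchy}, given $(H,\omega,\Gamma)$, the corner in the statement has law $\Cau([\widehat G]_m)$, where
\[
\widehat G=R-R\Gamma(\I/\varepsilon+\Gamma^\top R\Gamma)^{-1}\Gamma^\top R=(H-E'-\I\varepsilon\Gamma\Gamma^\top)^{-1}.
\]

We compare $\widehat G$ with $G=G(E'+\I\eta)$, for fixed $L$ and $a,b\leqslant m$. Put $x=Re_a$, $u=Ge_b$ and $\Xi=\varepsilon\Gamma\Gamma^\top-\eta$. We have $\widehat G-G=\I\widehat G\Xi G$ and $\|(\I/\varepsilon+\Gamma^\top R\Gamma)^{-1}\|\leqslant\varepsilon$. Hence
\begin{equation}\label{eq:twoterms}
|\widehat G_{ab}-G_{ab}|\leqslant|\langle x,\Xi u\rangle|+\varepsilon\,|\Gamma^\top x|\,|\Gamma^\top R\,\Xi u|.
\end{equation}
By Lemma \ref{lem:tight}, exchangeability and $|u|\leqslant|Re_b|$, the four quantities $|x|^2/N$, $|u|^2/N$, $\Tr R/N$ and $\Tr R^2/N^2$ are tight. Condition on $(H,\omega)$ and assume that they are bounded.

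If $\gamma_1,\dots,\gamma_M$ are the columns of $\Gamma$, then for any real vector $y$,
\begin{equation}\label{eq:sum}
\langle y,\Xi u\rangle=\varepsilon\sum_{l=1}^M\big(\langle y,\gamma_l\rangle\langle\gamma_l,u\rangle-N^{-1}\langle y,u\rangle\big).
\end{equation}
For fixed $y$ the summands are independent and centered, with variance at most $2|y|^2|u|^2/N^2$. Thus $\E|\langle x,\Xi u\rangle|^2=O(1/M)$. The $k$-th coordinate of $\Gamma^\top R\,\Xi u$ is \eqref{eq:sum} with $y=R\gamma_k$. Given $\gamma_k$, the same variance bound applies to the terms $l\neq k$, and $\E|R\gamma_k|^2=O(N)$. The summand $l=k$ has a bounded second moment, because $\langle\gamma_k,R\gamma_k\rangle$ and $\langle\gamma_k,u\rangle$ have bounded fourth moments. So $\E|\Gamma^\top R\,\Xi u|^2=O(1)$. Since $\E|\Gamma^\top x|^2=O(M)$, the right side of \eqref{eq:twoterms} is $O_\P(M^{-1/2})$.

Now let $L\to\infty$. By \eqref{eq:iter} and exchangeability, $(G_{aa})_{a\leqslant m}$ converges to $(g_a)_{a\leqslant m}$, independently of $\omega$. By the Ward identity, $N^{-2}\sum_{i,j}|G_{ij}|^2=L^{-1}\int\Im g\,\dd\LL(E'+\I\eta)$, so $G_{ab}\to0$ in probability for $a\neq b$.
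\end{proof}

\section{Approximation by a Cauchy divisible ensemble}\label{sec:approx}

In this section $m$ and $M$ are fixed. We let $H^\circ$ be the minor of $H$ of size $n=N-2M$ obtained by removing the first $2M$ rows and columns. The matrix $\Gamma$ is $n\times M$, with independent centered Gaussian entries of variance $1/n$. We call two sequences of random vectors \emph{equivalent} if both are tight and the L\'evy--Prokhorov distance between their laws tends to zero.

\begin{proposition}\label{prop:approx}
Suppose that $\nu\neq\delta_E$, and fix $\varepsilon>0$. Then
\[
\big(\omega,[(H-E')^{-1}]_m\big)\qquad\text{and}\qquad\big(\omega,[(H^\circ+\varepsilon\Gamma\CC_M\Gamma^\top-E')^{-1}]_m\big)
\]
are equivalent.
\end{proposition}

\subsection{Planting rows}

Let $A$ be the upper left $2M\times2M$ block of $H$, and let $h_1,\dots,h_{2M}\in\R^n$ be the remaining parts of the first $2M$ rows. A family of random vectors is \emph{symmetric} if its law is unchanged when a signed permutation of the coordinates is applied to any one of them. A sequence of random vectors $h$ is \emph{flat with mass $t$} if $\|h\|_\infty\to0$ and $|h|^2\to t$ in probability.

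\begin{lemma}\label{lem:plant}
Fix $v\in\operatorname{supp}\nu$ and $s_k,t_k>0$ for $k\leqslant M$. There are laws $\Q_N$ for $H$ such that:
\begin{itemize}
\item[(i)] $\E_{\Q_N}\Phi-\E\Phi\to0$, uniformly over functions $|\Phi|\leqslant1$ of $H$ that are invariant under permutations of the indices;
\item[(ii)] $H^\circ$ has its original law and is independent of the first $2M$ rows, and the family $(h_k)$ is symmetric conditionally on $A$;
\item[(iii)] for $k\leqslant M$, $h_k$ is flat with mass $t_k$ and $h_{M+k}$ is flat with mass $0$, and
\[
A\to\begin{pmatrix}v&\diag(s_k)\\\diag(s_k)&v\end{pmatrix}\quad\text{in probability.}
\]
\end{itemize}
\end{lemma}

\begin{proof}
For $p\neq q$ define
\[
\chi(p,q)=\Big(H_{pp},\ H_{qq},\ H_{pq},\ \sum_{j\neq p,q}H_{pj}^2,\ \max_{j\neq p,q}|H_{pj}|,\ \sum_{j\neq p,q}H_{qj}^2\Big).
\]
By \eqref{eq:rv} and independence, on the region where the third coordinate is positive, $N$ times the law of $\chi(p,q)$ converges vaguely to
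\[
\Lambda=\nu\otimes\nu\otimes\beta s^{-1-\alpha}\dd s\otimes\mathrm{Law}\Big(\sum\xi_l,\max\sqrt{\xi_l}\Big)\otimes\mathrm{Law}\Big(\sum\xi_l\Big).
\]
The point $(v,v,s_k,t_k,0,0)$ lies in the support of $\Lambda$. Indeed, for any integer $\ell$, with positive probability $(\xi_l)$ has $\ell$ points very close to $t_k/\ell$ while its other points have a very small sum. Fix $\delta<\min_ks_k/2$. Let $\varphi_k\geqslant0$ be continuous and supported within distance $\delta$ of that point, with $\int\varphi_k\,\dd\Lambda=1$. Put
\[
\psi_k(p)=\sum_{q\neq p}\varphi_k(\chi(p,q)).
\]
At most one term of this sum is nonzero, so $\psi_k$ is bounded.

Consider a product of finitely many such sums, at distinct fixed vertices $p_1,p_2,\dots$. A term in which the indices $p_1,q_1,p_2,q_2,\dots$ are not all distinct requires a large entry $H_{p_ap_b}$, or two large entries $H_{p_aq},H_{p_bq}$ for some $q$. This event has probability $O(1/N)$. In the other terms, the factors share only finitely many entries, which tend to zero in probability and are independent of the $H_{p_aq_a}$. So the expectation of the product tends to $1$. In particular, $N^{-1}\sum_p\psi_k(p)\to1$ in $L^2$. By exchangeability, uniformly in $\Phi$,
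\[
\E\Phi=\E\Big[\Phi\prod_{k=1}^M\psi_k(k)\Big]+o(1)=N^M\E\Big[\Phi\prod_{k=1}^M\varphi_k(\chi(k,M+k))\Big]+o(1).
\]

Let $\Q_N$ have density proportional to the last product. Then (i) holds. The density depends only on $A$ and on the norms $|h_k|,\|h_k\|_\infty$, which gives (ii). The limits in (iii) hold up to errors $O(\sqrt\delta)$ on its support. We conclude by letting $\delta=\delta_N\to0$ slowly enough that (i) still holds.
\end{proof}

\subsection{Flat vectors act as Gaussian vectors}

We state the next lemma for $R$. It will be applied to $R^\circ=(H^\circ-E')^{-1}$.

\begin{lemma}\label{lem:clt}
Let $h_1,\dots,h_\ell$ be a symmetric family, independent of $(H,\omega)$, with $h_k$ flat with mass $t_k\geqslant0$. Consider $\omega$ together with the array $\langle x,Rx'\rangle$, where $x,x'\in\{e_1,\dots,e_m,h_1,\dots,h_\ell\}$. It is equivalent to the same array with $h_k$ replaced by $\sqrt{t_k}\gamma_k$, where the $\gamma_k$ are independent centered Gaussian vectors of covariance $1/N$.
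\end{lemma}

\begin{proof}
The vectors $\sqrt{t_k}\gamma_k$ satisfy the same hypotheses. It therefore suffices to approximate the law of the array in a way that depends on $(h_k)$ only through $(t_k)$. Condition on $H$, on $\omega$ and on the unordered absolute values of the entries of each $h_k$. The $h_k$ are then independent uniform signed permutations of fixed vectors. For a symmetric matrix $B$, a vector $x$ and $k\neq l$,
\begin{equation}\label{eq:second}
\begin{gathered}
\E\langle h_k,x\rangle^2=\frac{|h_k|^2|x|^2}N,\qquad
\E\langle h_k,Bh_l\rangle^2=\frac{|h_k|^2|h_l|^2}{N^2}\Tr B^2,\\
\E\Big(\langle h_k,Bh_k\rangle-\frac{|h_k|^2}N\Tr B\Big)^2\leqslant\frac{4|h_k|^4}{N^2}\sum_{i\neq j}B_{ij}^2+\frac{2\|h_k\|_4^4}N\sum_iB_{ii}^2.
\end{gathered}
\end{equation}
With $B=R$, these bounds and Lemma \ref{lem:tight} give tightness.

Now split $R=\sum_{|\mu_j|\leqslant T}v_jv_j^\top/\mu_j+B$. Then $N^{-2}\Tr B^2=\sum_{|\mu_j|>T}\mu_j^{-2}$, and this is also the average over $a$ of $|Be_a|^2/N$. Moreover $|B_{ii}|\leqslant|R_{ii}|+Tr(i)$ and $\|h_k\|_4\to0$. By Lemma \ref{lem:tight} and \eqref{eq:second}, as $N\to\infty$ and then $T\to\infty$,
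\[
\langle h_k,Be_a\rangle\to0,\qquad\langle h_k,Bh_l\rangle-\delta_{kl}t_kN^{-1}\Tr B\to0\qquad\text{in probability.}
\]

It remains to consider the projections $\langle h_k,v_j\rangle$ with $|\mu_j|\leqslant T$. Their number is tight, as are the $1/|\mu_j|$. Let $x=\sum_{|\mu_j|\leqslant T}c_jv_j$ with $\sum c_j^2$ bounded. Then $x_i^2\leqslant CT^2r(i)$, so $N^{-1}\sum x_i^4$ is tight. Averaging over the signs of $h=h_k$ gives
\[
\prod_i\cos(h_ix_i)=\exp\Big(-\frac12\sum_ih_i^2x_i^2\Big)+O\Big(\sum_ih_i^4x_i^4\Big).
\]
The error has mean $O(\|h\|_4^4N^{-1}\sum x_i^4)\to0$. By \eqref{eq:second} applied to $\diag(x_i^2)$, we have $\sum h_i^2x_i^2-t_k\sum c_j^2\to0$. So, given $(H,\omega)$, the projections are asymptotically independent Gaussian variables of variances $t_k$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:approx}]
It suffices to argue along subsequences. By Lemma \ref{lem:clt}, we may assume that $\omega$ and the array of $R^\circ$ on $e_1,\dots,e_m$ and the columns of $\Gamma$ converge in law. Denote the blocks of the limiting array by $U_{ee},U_{e\Gamma},U_{\Gamma\Gamma}$. For Lebesgue-almost every real diagonal $M\times M$ matrix $\tau$, the matrix $\tau^{-1}+U_{\Gamma\Gamma}$ is almost surely invertible. For such $\tau$, \eqref{eq:wood} gives, jointly with $\omega$,
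\begin{equation}\label{eq:target}
[(H^\circ+\Gamma\tau\Gamma^\top-E')^{-1}]_m\to U_{ee}-U_{e\Gamma}(\tau^{-1}+U_{\Gamma\Gamma})^{-1}U_{e\Gamma}^\top.
\end{equation}

Pick $v\in\operatorname{supp}\nu$ with $v\neq E$. Whatever the sign of $\tau_k$, we can choose $s_k,t_k>0$ such that
\[
v-E-\frac{s_k^2}{v-E}=-\frac{t_k}{\tau_k}.
\]
Let $\Q_N$ be given by Lemma \ref{lem:plant}, and let $\mathbf h$ be the $n\times2M$ matrix with columns $h_k$. By Schur's formula, the restriction of $(H-E')^{-1}$ to the last $n$ indices is
\[
R^\circ+R^\circ\mathbf h\,(A-E'-\mathbf h^\top R^\circ\mathbf h)^{-1}\,\mathbf h^\top R^\circ.
\]
Put $s=\diag(s_k)$ and $t=\diag(t_k)$. By Lemma \ref{lem:clt}, under $\Q_N$ the matrix to be inverted converges to
\[
\begin{pmatrix}v-E-t^{1/2}U_{\Gamma\Gamma}t^{1/2}&s\\s&v-E\end{pmatrix},
\]
and the first $m$ rows of $R^\circ\mathbf h$ converge to $(U_{e\Gamma}t^{1/2},0)$. The Schur complement of the lower right block is $-t^{1/2}(\tau^{-1}+U_{\Gamma\Gamma})t^{1/2}$. Hence, under $\Q_N$, the block of $(H-E')^{-1}$ on the indices $2M+1,\dots,2M+m$ converges to the right side of \eqref{eq:target}, jointly with $\omega$.

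Let $F$ be bounded and continuous. Let $\Phi(H)$ be the average of $F(\omega,(R_{i_ai_b})_{a,b\leqslant m})$ over $\omega$ and over all distinct $i_1,\dots,i_m$. Tuples meeting the first $2M$ indices are negligible, and the other indices are exchangeable under $\Q_N$. By Lemma \ref{lem:plant}(i), $[R]_m$ has the limit \eqref{eq:target} under the original law too, jointly with $\omega$.

Finally, by rotation invariance of $\Gamma$, the matrix $\varepsilon\Gamma\CC_M\Gamma^\top$ has the law of $\Gamma\tau\Gamma^\top$, where $\tau$ lists the eigenvalues of $\varepsilon\CC_M$. These have a joint density, and we conclude by dominated convergence.
\end{proof}

\section{Proofs of main results}\label{sec:proofs}

We first combine the last two sections.

\begin{proposition}\label{prop:corner}
If $E\in\A$ and $\nu\neq\delta_E$, then $(\omega,[R]_m)\to(\omega,\mathbf R_m)$ in distribution for every $m$.
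\end{proposition}

\begin{proof}
Choose $M=M_N\to\infty$ so slowly that $M=o(N)$ and, for every fixed integer $L$, the distance between the two laws in Proposition \ref{prop:approx} with $\varepsilon=L/M$ still tends to zero. Apply Proposition \ref{prop:relax} to the minor $H^\circ$, and let $L\to\infty$.
\end{proof}

The corners determine the spectral data through the following sampling argument.

\begin{lemma}\label{lem:sample}
For each $N$, let $\mathcal K=\sum_j\theta_jf_j\otimes f_j$ be a random kernel of finite rank on a probability space, with $(f_j)$ orthonormal. Put $\mathcal K_k=\sum_j\theta_j^kf_j\otimes f_j$ and $r(x)=\mathcal K_2(x,x)$, and suppose that $\int r^2$ is tight. Let $o_1,o_2,\dots$ be independent samples from the space.

For $k\geqslant3$, the variables $\mathcal K_k(o_a,o_b)$ and $\sum_j\theta_j^k$ are limits in probability, uniformly in $N$, of polynomials in the $\mathcal K(o_c,o_d)$, $c\neq d$. Given two such sequences of kernels, the same polynomials can be used for both.
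\end{lemma}

\begin{proof}
We approximate $\mathcal K_{k+1}(o_a,o_b)=\int\mathcal K(o_a,x)\mathcal K_k(x,o_b)\,\dd x$ by an average over $\ell$ fresh samples $x$. The conditional variance of this average is at most
\[
\ell^{-1}\int\mathcal K(o_a,x)^2\mathcal K_k(x,o_b)^2\,\dd x.
\]
For $k=1$ and $a\neq b$, the integral has conditional mean $\int r^2$ given $\mathcal K$. For $k\geqslant2$ and any $a,b$, we use
\[
\mathcal K_k(x,y)^2\leqslant\Big(\int r\Big)^{k-2}r(x)r(y),
\]
and the fact that $\int\mathcal K(o_a,x)^2r(x)\,\dd x$ has conditional mean $\int r^2$. In both cases the integral is tight. The average involves $\mathcal K$ and $\mathcal K_k$ only at pairs of different samples, so induction on $k$ gives the claim for $\mathcal K_k(o_a,o_b)$. One more average gives it for $\sum_j\theta_j^k=\int\mathcal K_k(x,x)\,\dd x$. The polynomials depend only on the sample sizes, which can be chosen large enough for both sequences.
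\end{proof}

\begin{proof}[Proof of Theorem \ref{theo:main}]
We apply Lemma \ref{lem:sample} to two kernels. The first is $R$, on $\{1,\dots,N\}$ with the uniform measure. It has $\theta_j=1/\mu_j$ and $f_j=v_j$, and $\int r^2$ is tight by Lemma \ref{lem:tight}.

The second lives on $\{1,\dots,N\}\times\HH$, with the product of the uniform measure and $P_E$. It is
\[
\widetilde{\mathcal K}\big((i,g),(i',g')\big)=\sqrt{\Im g\,\Im g'}\;\CC_N(i,i'),
\]
with $\CC_N$ independent of $\omega$. Write the eigenvalues of $\CC_N$ as $\cot(\phi_j/2)$ with $\phi_j\in(-\pi,\pi]$, and its eigenvectors as $\tilde u_j$. By a change of variables, the angles have density proportional to $\prod_{j<k}|e^{\I\phi_j}-e^{\I\phi_k}|$, that of the circular orthogonal ensemble. The eigenvectors form an independent Haar orthogonal matrix. Since $\E\Im g=\pi\rho$, the spectral data of $\widetilde{\mathcal K}$ are
\[
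\tilde\theta_j=\frac{\pi\rho}N\cot\frac{\phi_j}2,\qquad\tilde f_j(i,g)=\sqrt{\frac{\Im g}{\pi\rho}}\,\sqrt N\tilde u_j(i).
\]
A randomly chosen $\phi_j$ is uniform, so $\sum\tilde\theta_j^2$ is tight. Given the angles, $\int\tilde r^2$ has mean at most $3\,\E\sigma^4\,(\sum\tilde\theta_j^2)^2$, so it is tight as well.

The points $\rho/\tilde\theta_j=(N/\pi)\tan(\phi_j/2)$ converge to $\mathrm{Sine}_1$. Finitely many entries of a Haar matrix, multiplied by $\sqrt N$, converge to independent standard Gaussian variables. So the marked points $(\rho/\tilde\theta_j,(\tilde f_j(o_a))_{a\leqslant m})$ converge to the limit in Theorem \ref{theo:main}, independently of $\omega$.

Finitely many sampled indices are distinct with high probability, and corners of $\CC_N$ are standard Cauchy. By Proposition \ref{prop:corner}, the off-diagonal sampled arrays of the two kernels therefore have the same limit, jointly with $\omega$. By Lemma \ref{lem:sample}, the joint laws of the moments of the measures
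\[
\sum_j\theta_j^4\,\delta_{\theta_j},\qquad\sum_j\theta_j^4f_j(o_a)f_j(o_b)\,\delta_{\theta_j}\quad(a,b\leqslant m)
\]
are asymptotically the same for the two kernels. These measures have tight total variations and tight supports. So the same holds for their integrals against any continuous function, in particular against $\theta^{-4}F(\rho/\theta)$ with $F\in C_c(\R)$.

Thus $\sum_j\delta_{\rho\mu_j}$ and the measures $\sum_jv_j(a)v_j(b)\delta_{\rho\mu_j}$ converge jointly to $\sum_j\delta_{x_j}$ and $\sum_j\sigma_a\sigma_b\mathcal N_{j,a}\mathcal N_{j,b}\delta_{x_j}$, and the limit is independent of $\omega$. Since $\mathrm{Sine}_1$ is simple, each point converges together with its mark $(v_j(a))_{a\leqslant m}$, up to sign. Finally, $N\rho(\lambda_j-E)=\rho\mu_j+\rho\omega$, and an independent translation does not change the law of the limit.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:que}]
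The number of eigenvalues in the window is tight, and by Theorem \ref{theo:main} they are simple with high probability. For each of them $v_j(i)^2\leqslant(T+1)^2r(i)$, so $N^{-1}\sum_if(v_j(i))^2$ is tight by Lemma \ref{lem:tight}. By exchangeability, we may replace $I$ by a uniformly random set of the same size. The average of $f(v_j(i))$ over $I$ then differs from the average over all indices by $O_\P(|I|^{-1/2})$.

The same bound applies to $I=\{1,\dots,m\}$, uniformly in $m$. For this set, by Theorem \ref{theo:main}, the average converges in law to the mean of $m$ independent copies of $f(\sigma\mathcal N)$. We conclude by letting $m\to\infty$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{theo:deloc}]
Let $\eta=(\log N)^3/N$, and choose an $\eta$-net of $K$ with $O(N)$ points. By Theorem \ref{theo:local}(a), with probability tending to one, $D(E+\I\eta)\leqslant c_0$ for all $E$ in the net. Apply \eqref{eq:uncond} with $p>2/\varepsilon$ and take a union bound. With probability tending to one, $|G_{ii}(E+\I\eta)|\leqslant N^\varepsilon$ for all $i$ and all $E$ in the net. For $\lambda_j\in K$, choose $E$ in the net with $|\lambda_j-E|\leqslant\eta$. Then, for large $N$,
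\[
u_j(i)^2\leqslant2\eta\Im G_{ii}(E+\I\eta)\leqslant N^{-1+2\varepsilon}.\qedhere
\]
\end{proof}

\end{document}
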